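\documentclass[12pt]{amsart}
\usepackage{enumerate}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\co}{\mathbb{C}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\levi}{\mathcal{L}}
\newcommand{\rp}{\operatorname{Re}}
\newcommand{\ip}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bV}{{\mathbf V}}
\newcommand{\bX}{{\mathbf X}}
\newcommand{\bu}{{\mathbf u}}

\title{Failure of the Corona Theorem for a Real Analytic Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 32A65; Secondary 30H80, 32A35, 32T25, 32U05}

\keywords{Corona problem; finite type; plurisubharmonic polynomial;
  isolated zero}


\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
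\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
Suppose that $f_1$ and $f_2$ are bounded holomorphic functions on a
domain in $\co^n$, with $|f_1|+|f_2|$ bounded away from zero.  The
corona problem asks for a bounded holomorphic solution of
$f_1g_1+f_2g_2=1$.  We consider this problem for pseudoconvex domains
of finite type.  For each $n\ge4$, we construct a bounded,
contractible domain with nonsingular real algebraic boundary, strongly
pseudoconvex except at one point, and explicit $f_1$, $f_2$ for which
there is no bounded solution.  Every holomorphic solution grows, along
some sequence, at least like a negative power of the distance to the
boundary, so the $H^p$ corona theorem also fails for large finite $p$.
Dimensions $2$ and $3$ are left as a question.
\end{abstract}

\maketitle

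\section{Introduction}\label{sec1}

For a bounded holomorphic map ${\mathbf f}=(f_1,f_2)$ on the unit
disk, Carleson's corona theorem (\cite{c}) says that the equation
$f_1g_1+f_2g_2=1$ has a bounded holomorphic solution exactly when
$\|{\mathbf f}\|$ has a positive lower bound.  That is, a map which is
uniformly nonvanishing on the disk has no zeros on the maximal ideal
space of $H^\infty$.  In several variables the same statement can be
false on a pseudoconvex domain (\cite{s75}).  There are
counterexamples with $\cc^\infty$ boundary, due to Sibony in $\co^3$
(\cite{s87}) and to Forn{\ae}ss and Sibony in $\co^2$ (\cite{fs}); see
\cite{dkstw} for the history.

These smooth counterexamples are of infinite type.  We consider the
problem on bounded pseudoconvex domains of finite type, and in
particular on those with real analytic boundary (\cite{df},
\cite{da}), where to our knowledge it has been open.  Our main results
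(Theorems \ref{thm4.3} and \ref{thm5.1}) answer it in the negative in
every dimension $n\ge4$.  The domain is defined by one
plurisubharmonic polynomial, and it is strongly pseudoconvex at all
boundary points but one.

The failure is by a power of the boundary distance, so there is not
even a solution in the Hardy space $H^p$ when $p$ is large (Corollary
\ref{cor5.2}).  On a strongly pseudoconvex domain there are solutions
in $H^p$ for every finite $p$ (\cite{v}, \cite{amar}, \cite{ac}), and
on a domain such as ours there are solutions in $H^2$ (\cite{a}).  A
recent example in \cite{x} shows that the $H^p$ corona theorem can
fail for $p>2$, again at a point of infinite type.  In finite type,
the closest result we know is that of Du (\cite{du}), on the failure
of bounded solvability for $\bar\partial$.  That obstructs the usual
approach to the corona problem, but does not by itself give a
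counterexample.

One way to picture the construction is to start with a pseudoconvex
domain $\{\rp w+\Phi(\nu,y)<0\}$ in $\co^3$, where $\Phi$ has two
competing minima in the variable $\nu$.  The projection of this domain
to the $(y,w)$ plane has an inward corner, and functions depending
only on $(y,w)$ extend across the corner.  So a map ${\mathbf f}(y,w)$
with a zero just beyond the corner admits no solution that is
independent of $\nu$.  The use of forced analytic continuation against
the corona theorem goes back to \cite{s75}.  The new step is to
replace the coordinate $\nu$ by a polynomial which is not holomorphic.
It is close enough to holomorphic to preserve pseudoconvexity, yet at
small scales every bounded holomorphic function is, on average, almost
independent of it.

Our approach has parallels with the method of Coffman and Lebl (\cite{cl}) for
isolated zeros of real maps.  In \cite{cl} \S5, a complex valued
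function is extended off a hyperplane with control of its zeros, by
giving up holomorphic extension in favor of real analytic extension.
In Section \ref{sec3} we make an extension of this kind by a real
polynomial, and it is the lack of a holomorphic substitute that we
exploit.  In \cite{cl} \S4, a semialgebraic form of Alexander's trick
shrinks one fixed model into a point, with a damping factor to restore
regularity at the vertex.  Section \ref{sec4} does this with a high
power as the damping factor, so that the result is a polynomial.  The
vertex is then an isolated zero of a function with bounded argument;
where \cite{cl} takes a root of such a function, we take an imaginary
power, which repeats the obstruction at infinitely many scales.  The
proofs below do not depend on the theorems of \cite{cl}.

The obstruction itself, in Section \ref{sec5}, is the classical
residue condition for prescribing poles on an algebraic curve.  It has
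an analogue in algebraic geometry: a nef and big line bundle may be
trivial on a curve, while no section of any positive power extends the
trivialization (\cite{keel} \S3).

\section{Notation}\label{sec2}

\begin{notation}\label{not2.1}
  The Euclidean norm is $\|\cdot\|$, and for $x\in\co$ we abbreviate
  $\langle x\rangle=(1+|x|^2)^{1/2}$.  The letters $C$ and $c$ denote
  positive constants which may change from line to line.  For a real
  valued $\cc^2$ function $\Psi$ on $\co^m$, the subscripts $j$ and
  $\bar k$ denote complex partial derivatives, and the Levi form is
  $$\levi\Psi(\bX)=\sum_{j,k}\Psi_{j\bar k}X_j\overline{X_k}.$$
\end{notation}

\begin{defn}\label{def2.2}
  A holomorphic map ${\mathbf f}=(f_1,f_2):\Omega\to\co^2$ is a
  {\underline{corona pair}} if $c\le\|{\mathbf f}\|\le C$ on $\Omega$.
  A {\underline{left inverse}} of $\mathbf f$, on an open subset of
  $\Omega$, is a holomorphic map ${\mathbf g}=(g_1,g_2)$ on that
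  subset with $f_1g_1+f_2g_2\equiv1$.
\end{defn}

\begin{defn}\label{def2.3}
  Let $r$ be a smooth defining function for $\Omega$.  The
  {\underline{type}} of $\vec p\in\partial\Omega$ is the supremum of
  $\operatorname{ord}(r\circ\gamma)/\operatorname{ord}(\gamma-\vec p)$
  over nonconstant holomorphic germs $\gamma:(\co,0)\to(\co^n,\vec p)$,
  where $\operatorname{ord}$ is the order of vanishing at $0$
  (\cite{da}).
\end{defn}

\begin{prop}\label{prop2.4}
  \
  \begin{enumerate}[\rm (i)]
  \item Let $G=(G_1,\ldots,G_m)$ be a $\cc^2$ function of a complex
    variable $\tau$, with $G_2,\ldots,G_m$ holomorphic.  Put
    $\bX=G_\tau$, $B=(G_1)_{\bar\tau}$, and $H=(G_1)_{\tau\bar\tau}$.
    Then
    $$(\Psi\circ G)_{\tau\bar\tau}=\levi\Psi(\bX)+\Psi_{1\bar1}|B|^2
    +2\rp\Bigl(B\sum_j\Psi_{1j}X_j+\Psi_1H\Bigr).$$
  \item Let $1<\eta_0<\eta_1$, and let $J$ be holomorphic near the
    disk $\{|\eta-\eta_0|\le\eta_1\}$.  If $|J|\le S$ on this disk and
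    $|J|\le tS$ on $\{|\eta-\eta_0|\le1\}$, then
    $$|J(0)|\le t^\vartheta S,\qquad\mbox{where }
    \vartheta=\frac{\log(\eta_1/\eta_0)}{\log\eta_1}>0.$$
  \end{enumerate}
\end{prop}

\begin{rem}\label{rem2.5}
  Part (i) is the chain rule, and part (ii) is Hadamard's Three
  Circles Theorem.
\end{rem}

\section{Plurisubharmonic extension}\label{sec3}

This Section constructs a plurisubharmonic polynomial in four
variables $(\lambda,y,s,x)$.  We begin with the function having two
competing minima.  For $\bV=(V_1,V_2,V_3,V_4)\in\co^4$, let
\begin{equation}\label{eq1}
  K(\bV)=\|\bV\|^4+|V_1^2-3V_2^2|^2+\rp(V_1\overline{V_2})\ip(V_2^2).
\end{equation}

\begin{lem}\label{lem3.1}
  The homogeneous quartic $K$ has the following properties:
  \begin{enumerate}[\rm (i)]
  \item Every monomial of $K$ contains some $V_j$ and some
    $\overline{V_k}$;
  \item $K(\bV)\ge\frac12\|\bV\|^4$ and
    $\levi K(\bX)\ge\frac12\|\bV\|^2\|\bX\|^2$;
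  \item If $V_2^4=1$, then $K(\bV)\ge8$;
  \item $K(\pm e^{\zeta/4},e^{\zeta/4},0,0)
    =e^{\rp\zeta}\left(8\pm\sin(\frac12\ip\zeta)\right)$ for
    $\zeta\in\co$.
  \end{enumerate}
\end{lem}
\begin{proof}
  The last term of (\ref{eq1}) is
  $$T=\frac1{4i}\left(V_1V_2^2\overline{V_2}-V_1\overline{V_2}^3
  +\overline{V_1}V_2^3-\overline{V_1}V_2\overline{V_2}^2\right),$$
  which shows (i).  It satisfies $|T|\le|V_1||V_2|^3\le\frac12\|\bV\|^4$.
  Also $T_{1\bar1}=0$, $|T_{1\bar2}|\le|V_2|^2$, and
  $|T_{2\bar2}|\le|V_1V_2|$, so
  $|\levi T(\bX)|\le\frac32\|\bV\|^2\|\bX\|^2$.  The Levi form of
  $\|\bV\|^4$ is at least $2\|\bV\|^2\|\bX\|^2$, and the middle term of
  (\ref{eq1}) is nonnegative and plurisubharmonic, so (ii) holds.  If
  $V_2^4=1$, then $T=0$ and
  $$K(\bV)\ge(|V_1|^2+1)^2+(|V_1|^2-3)^2=8+2(|V_1|^2-1)^2.$$
  Property (iv) is a direct substitution.
\end{proof}

\begin{rem}\label{rem3.2}
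  By (iii) and (iv), the minimum of $K$ over $V_1$, $V_3$, $V_4$ has a
  concave corner at $V_2=1$, so it is not subharmonic.  The invariance
  hypothesis of Kiselman's minimum principle (\cite{k}) has been
  broken on purpose.
\end{rem}

\begin{notation}\label{not3.3}
  For $(\lambda,y,s,x)\in\co^4$ and $0<\epsilon\le1$, let
  \begin{align*}
    R&=1-x^{16}, & \bu&=(u_1,u_2)=(s^2R,\ xs^2R),\\
    \chi&=(1-|x|^6)^5, & h&=s^5\chi,\\
    b&=x+\epsilon h, & \bV&=(\lambda b,\ y,\ \lambda u_1^5,\ \lambda u_2^5).
  \end{align*}
\end{notation}

The polynomial $b$ extends the function $x$ off the hyperplane
$\{s=0\}$.  Near $x=0$ it agrees to high order with the holomorphic
function $x+\epsilon s^5$, but unlike that function it stays close to
$x$ wherever $\bu$ is small.  Only the first component of $\bV$ fails
to be holomorphic, and the next Lemma measures that failure.

\begin{lem}\label{lem3.4}
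  Let $(\lambda,y,s,x)$ depend holomorphically on a parameter $\tau$.
  At a point where $u_1\ne0$, put
  $$U=\|\bu\|,\qquad\sigma=\|\bV\|,\qquad
  \gamma=\|\bu_\tau\|/U,\qquad\theta=\min\{U^2,U^{-2}\}.$$
  Then, with an absolute constant $C$,
  \begin{align}
    |h|&\le CU^{5/2},\label{eq2}\\
    |(V_1)_{\bar\tau}|&\le C\epsilon\theta\sigma\gamma,\label{eq3}\\
    |(V_1)_{\tau\bar\tau}|&\le
    C\epsilon\theta\gamma\left(\|\bV_\tau\|+\sigma\gamma\right).\label{eq4}
  \end{align}
\end{lem}
\begin{proof}
  Step 1.  (Derivatives of $h$) Let
  $\beta=|R|/\langle x\rangle^{16}$, so $0<\beta\le1$.  From
  $U=|u_1|\langle x\rangle$, $x=u_2/u_1$, and
  $2s_\tau/s=(u_1)_\tau/u_1+16x^{15}x_\tau/R$, we get
  $$|s|^5=U^{5/2}\beta^{-5/2}\langle x\rangle^{-85/2},\qquad
  |x_\tau|\le\langle x\rangle^2\gamma,\qquad
  |s_\tau/s|\le C\langle x\rangle\gamma/\beta.$$
  Since $|R|\ge\bigl|1-|x|^{16}\bigr|
  \ge c\langle x\rangle^{15}\bigl|1-|x|\bigr|$, we have
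  $\bigl|1-|x|^6\bigr|\le C\langle x\rangle^6\beta$.  So for $j=0,1,2$,
  the derivatives of $\chi$ of order $j$ are bounded by
  $C\langle x\rangle^{30-j}\beta^{5-j}$.  Substituting into
  $$h_\tau=s^5\Bigl(5\chi\frac{s_\tau}s+\chi_xx_\tau\Bigr),\qquad
  h_{\bar\tau}=s^5\chi_{\bar x}\overline{x_\tau},\qquad
  h_{\tau\bar\tau}=s^5\Bigl(5\chi_{\bar x}\frac{s_\tau}s
  +\chi_{x\bar x}x_\tau\Bigr)\overline{x_\tau},$$
  we find that $h$ and these derivatives, of order $j=0,1,2$, are
  bounded by
  $$CU^{5/2}\beta^{5/2-j}\langle x\rangle^{j-25/2}\gamma^j.$$
  This proves (\ref{eq2}).  For $|x|\le\frac12$ we have in addition
  $\beta\ge c$, $|\chi_{\bar x}|\le C|x|^5$, and
  $|\chi_{x\bar x}|\le C|x|^4$.  So with $m=\min\{1,|x|\}$, for all
  $x$,
  \begin{equation}\label{eq5}
    |h_\tau|\le CU^{5/2}\gamma,\qquad
    |h_{\bar\tau}|\le CU^{5/2}m^4\langle x\rangle^{-2}\gamma,\qquad
    |h_{\tau\bar\tau}|\le CU^{5/2}m^2\gamma^2.
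  \end{equation}

  Step 2.  (Comparison with $\bV$) Let ${\mathbf b}=(b,u_1^5,u_2^5)$,
  $\rho=\|{\mathbf b}\|$, and $\rho_1=\min\{1,\rho\}$.  Then
  $U^5\le4\rho$ and $|\lambda|\rho\le\sigma$.  By (\ref{eq2}),
  $|x|\le|b|+|h|\le\rho+C\rho^{1/2}$, so $m^2\le C\rho_1$.  Also
  $U^{5/2}\rho_1\le4\theta\rho$: for $U\le1$ this follows from
  $U^{5/2}\le\theta$, and for $U\ge1$ from $U^{5/2}\le\theta U^5$.
  Now (\ref{eq5}) gives
  \begin{equation}\label{eq6}
    |h_{\bar\tau}|\le C\theta\rho\rho_1\langle x\rangle^{-2}\gamma,
    \qquad|h_{\tau\bar\tau}|\le C\theta\rho\gamma^2.
  \end{equation}
  Since $(V_1)_{\bar\tau}=\epsilon\lambda h_{\bar\tau}$, (\ref{eq3})
  follows.

  Step 3.  (The derivative of $\lambda$) By (\ref{eq5}),
  $$\|{\mathbf b}_\tau\|\le C\bigl(\langle x\rangle^2+U^{5/2}+U^5\bigr)\gamma
  \le C\langle x\rangle^2\max\{1,\rho\}\gamma.$$
  The vector $\lambda_\tau{\mathbf b}+\lambda{\mathbf b}_\tau$
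  consists of three components of $\bV_\tau$, so
  $|\lambda_\tau|\rho\le\|\bV_\tau\|+|\lambda|\|{\mathbf b}_\tau\|$.
  Multiplying by $\rho_1\langle x\rangle^{-2}\le1$, and using
  $\rho_1\max\{1,\rho\}=\rho$,
  $$|\lambda_\tau|\rho\rho_1\langle x\rangle^{-2}
  \le\|\bV_\tau\|+C\sigma\gamma.$$
  This and (\ref{eq6}), applied to
  $(V_1)_{\tau\bar\tau}=\epsilon(\lambda_\tau h_{\bar\tau}
  +\lambda h_{\tau\bar\tau})$, give (\ref{eq4}).
\end{proof}

\begin{thm}\label{thm3.5}
  For all sufficiently small $\epsilon>0$, the real polynomial
  $$P(\lambda,y,s,x)=K(\bV)+\|\bu\|^2\|\bV\|^4$$
  is plurisubharmonic on $\co^4$.
\end{thm}
\begin{proof}
  By continuity, it is enough to show that $P_{\tau\bar\tau}\ge0$
  along each complex line, at points where $u_1\ne0$.  Use the
  notation of Lemma \ref{lem3.4}, and let
  $E=\|\bV_\tau\|+\sigma\gamma$.  We apply Proposition \ref{prop2.4}
  (i) to $G=(\bV,\bu)$ and the plurisubharmonic function
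  $\Psi(\bV,\bu)=K(\bV)+\|\bu\otimes\bV\otimes\bV\|^2$ on $\co^6$.

  By Lemma \ref{lem3.1},
  $\levi\Psi(G_\tau)\ge\frac12\sigma^2\|\bV_\tau\|^2+Y^2$, where
  $$Y=\|\bu_\tau\otimes\bV\otimes\bV+\bu\otimes\bV_\tau\otimes\bV
  +\bu\otimes\bV\otimes\bV_\tau\|.$$
  The triangle inequality gives
  $U\sigma^2\gamma\le Y+2U\sigma\|\bV_\tau\|$.  So
  $\min\{1,U\}\sigma E\le Y+3\sigma\|\bV_\tau\|$, and
  \begin{equation}\label{eq7}
    \levi\Psi(G_\tau)\ge c\min\{1,U^2\}\sigma^2E^2.
  \end{equation}

  The term $\Psi_{1\bar1}|B|^2$ is nonnegative.  For the remaining
  terms, $|\Psi_1|\le C(1+U^2)\sigma^3$, the derivatives of $\Psi_1$
  with respect to $\bV$ are bounded by $C(1+U^2)\sigma^2$, and those
  with respect to $\bu$ by $CU\sigma^3$.  By (\ref{eq3}) and
  (\ref{eq4}), these terms have total magnitude at most
  $$C(1+U^2)\left(\sigma^2E\,|(V_1)_{\bar\tau}|
  +\sigma^3|(V_1)_{\tau\bar\tau}|\right)
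  \le C\epsilon(1+U^2)\theta\sigma^2E^2.$$
  Since $(1+U^2)\theta\le2\min\{1,U^2\}$, and the constants do not
  depend on $\epsilon$, this is dominated by (\ref{eq7}) when
  $\epsilon$ is small.
\end{proof}

One such $\epsilon$ is fixed from now on, and constants may depend on
it.

\section{Coning to a boundary point}\label{sec4}

The obstruction to be found in $P$ involves large values of $s$ and
$x$.  To bring it into every neighborhood of one point, we regard $s$
and $x$ as functions of a direction in $\co^3$, and use $\lambda$ and
$y$ as damping factors.

\begin{notation}\label{not4.1}
  Let $A=500$, $N=2A(A-1)$, and $M=2N+1$; no attempt is made to
  minimize these numbers.  For $\vec z=(z_0,z_1,z_2)\in\co^3$, define
  the polynomials
  $$\mu=z_0^{19},\qquad v=z_0z_1^2(z_0^{16}-z_2^{16}),\qquad
  \lambda=\mu^A,\qquad y=v^{A-1}.$$
  For $z_0\ne0$, let $s=z_1/z_0$ and $x=z_2/z_0$, so that $v=\mu u_1$,
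  and let $$Q(\vec z)=P(\lambda,y,s,x).$$
  A set or function is {\underline{invariant}} if it is unchanged when
  $\vec z$ is multiplied by a $19^{th}$ root of unity.  All the above
  functions are invariant.  The map $\vec z\mapsto(\mu,s,x)$ is a
  covering of $(\co\setminus\{0\})\times\co^2$ by $\{z_0\ne0\}$, whose
  fibers are the orbits of this action.
\end{notation}

\begin{lem}\label{lem4.2}
  $Q$ extends to a nonnegative, plurisubharmonic polynomial on $\co^3$
  which vanishes at $\vec0$ and is weakly increasing along each ray
  from $\vec0$.
\end{lem}
\begin{proof}
  In the variables $s,\bar s,x,\bar x$, the components of $\bu$ have
  degree at most $19$ and those of $\bV$ have degree at most $95$, so
  $P$ has degree at most $418$.  By Lemma \ref{lem3.1} (i), each
  monomial of $P$ contains $\lambda$ or $y$, and also $\bar\lambda$ or
  $\bar y$.  Both $\lambda$ and $y$ are divisible by $z_0^{499}$, so
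  all denominators are cleared and $Q$ is a polynomial divisible by
  $|z_0|^2$.  It is nonnegative and plurisubharmonic for $z_0\ne0$,
  and hence everywhere.

  Multiplying $\vec z$ by $L^{1/19}$, $L>0$, leaves $\bu$ fixed and
  replaces $\bV$ by $L^{A-1}(LV_1,V_2,LV_3,LV_4)$.  So for $z_0\ne0$,
  with $T$ as in the proof of Lemma \ref{lem3.1}, the derivative of
  $Q(L^{1/19}\vec z)$ at $L=1$ is at least
  $$4(A-1)Q-12|V_1V_2|^2-|T|\ge4(A-1)Q-\tfrac72\|\bV\|^4
  \ge(4A-11)Q\ge0.$$
  For $z_0=0$, $Q$ vanishes along the whole ray.
\end{proof}

\begin{thm}\label{thm4.3}
  For $n\ge4$, use coordinates
  $(\vec z,w,\vec z\,')\in\co^3\times\co\times\co^{n-4}$, and let
  \begin{equation}\label{eq8}
    r=\rp w+|w|^2(1+\|\vec z\|^2)+Q(\vec z)+\|\vec z\|^{2M}+\|\vec z\,'\|^2,
    \qquad\Omega=\{r<0\}.
  \end{equation}
  Then $r$ is a plurisubharmonic polynomial, and:
  \begin{itemize}
  \item $\Omega$ is a bounded, contractible domain, and $dr\ne0$ on
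    $\{r=0\}=\partial\Omega$;
  \item $\Omega$ is strongly pseudoconvex at each boundary point other
    than the origin, and the origin has type at most $2M$;
  \item $\rp w<0$ at each point of $\overline\Omega$ other than the
    origin.
  \end{itemize}
\end{thm}
\begin{proof}
  All terms of $r$ after the first are nonnegative and
  plurisubharmonic.  On $\{r\le0\}$ we have $|w|\le1$ and
  $\|\vec z\|^{2M}+\|\vec z\,'\|^2\le\frac14$, and $\rp w<0$ except at
  the origin.

  By Lemma \ref{lem4.2}, $r$ has positive radial derivative in
  $(\vec z,\vec z\,')$ wherever this vector is nonzero.  Where it is
  zero, $r=\rp w+|w|^2$, whose differential does not vanish on its
  zero set.  So $dr\ne0$ on $\{r=0\}$, and $\Omega$ deformation
  retracts onto a disk in the $w$-axis.

  The function $|w|^2(1+\|\vec z\|^2)+\|\vec z\|^{2M}$ is strictly
  plurisubharmonic in $(\vec z,w)$ where $(\vec z,w)\ne(\vec0,0)$,
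  which gives the strong pseudoconvexity.  Finally, let $\gamma$ be a
  holomorphic curve through the origin, vanishing to order $j$.  On a
  small circle $|\tau|=\ell$, the mean of $\rp w\circ\gamma$ is $0$,
  so the mean of $r\circ\gamma$ is at least $c\ell^{2Mj}$.  Hence
  $\operatorname{ord}(r\circ\gamma)\le2Mj$.
\end{proof}

So on $\overline\Omega$, the function $w$ has an isolated zero and
bounded argument.  Let
$$a=\frac1{100},\qquad w_0=-8+\frac{a^2}2,$$
and define, using the principal branch of the logarithm,
\begin{equation}\label{eq9}
  f_1=\frac{w_0\,y^4}{w}-1,\qquad f_2=\left(\frac w{w_0}\right)^i-1.
\end{equation}

\begin{lem}\label{lem4.4}
  The map ${\mathbf f}=(f_1,f_2)$ is a corona pair on $\Omega$.
\end{lem}
\begin{proof}
  On $\Omega$, $\frac12|y|^4\le Q<|w|$ and $|\arg(w/w_0)|<\frac\pi2$,
  so $|f_1|\le17$ and $|f_2|\le e^{\pi/2}+1$.  If ${\mathbf f}$ tended
  to ${\mathbf0}$ along a sequence in $\Omega$, then along that
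  sequence
  \begin{equation}\label{eq10}
    \arg(w/w_0)\to0\qquad\mbox{and}\qquad w_0y^4/w\to1.
  \end{equation}
  In particular $y\ne0$ eventually, so $z_0\ne0$ and $\bV$ is defined.
  The vectors $\widetilde\bV=|w_0/w|^{1/4}\bV$ satisfy
  $K(\widetilde\bV)\le|w_0/w|Q<|w_0|$, so a subsequence converges.  By
  (\ref{eq10}), the second component of the limit has fourth power
  $1$.  Lemma \ref{lem3.1} (iii) then gives $8\le|w_0|$, a
  contradiction.
\end{proof}

\section{Growth of left inverses}\label{sec5}

The following Theorem is the main result.  Its proof uses two families
of analytic disks, near the two minima of $K$, which bounded
holomorphic functions can hardly tell apart.  Their construction is
postponed to Lemma \ref{lem5.4}.  For $t>0$, denote
$$D_t=\{\vec z\in\co^3:Q(\vec z)+\|\vec z\|^{2M}<C_0t^{4N}\},\qquad
C_0=1+\max\{K(\bV):\|\bV\|\le7\}.$$

\begin{thm}\label{thm5.1}
  Let $\Omega\subseteq\co^n$, $n\ge4$, be the domain {\rm(\ref{eq8})},
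  and let $\mathbf f$ be the corona pair {\rm(\ref{eq9})}.  There is
  some $\kappa>0$ such that for any ball $\mathcal B$ centered at the
  origin, and any left inverse $\mathbf g$ of $\mathbf f$ on
  $\Omega\cap\mathcal B$,
  \begin{equation}\label{eq11}
    \limsup_{\Omega\ni\vec p\to\vec0}\
    \dist(\vec p,\partial\Omega)^\kappa\,\|{\mathbf g}(\vec p)\|>0.
  \end{equation}
  In particular, $\mathbf f$ has no bounded left inverse.
\end{thm}
\begin{proof}
  Step 1.  (Reductions) Only points with $\vec z\,'=\vec0$ will be
  used, and we omit that variable.  Let $\eta_0=C_0+2$ and
  $\eta_1=\eta_0+\frac{a^2}4$, let $\vartheta$ be as in Proposition
  \ref{prop2.4} (ii), and let $\kappa=\vartheta/(4N)$.  For a large
  integer $k$, define $\delta$ and $t>0$ by
  $\delta=t^{4N}=e^{-2\pi k}$.  The invariant sets
  $$\Sigma_\delta=\left\{(\vec z,w):\vec z\in D_t,\
  |w|\le(2\eta_1+9)\delta,\ r(\vec z,w)\le-\tfrac{a^2}8\delta\right\}$$
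  shrink to the origin as $k\to\infty$.  Their distance from
  $\partial\Omega$ is at least $c\delta$, because $r$ is Lipschitz on
  bounded sets.  So it is enough to show that
  \begin{equation}\label{eq12}
    S:=\sup_{\Sigma_\delta}\|{\mathbf g}\|\ge c\,\delta^{-\kappa}.
  \end{equation}
  Since $\mathbf f$ is invariant, averaging $\mathbf g$ over the
  $19^{th}$ roots of unity gives a left inverse and does not increase
  $S$.  We may therefore assume that $\mathbf g$ is invariant.

  Step 2.  (A disk across the corner) For $|\zeta|\le a$, let
  $$W(\zeta)=-8e^\zeta-\zeta^2+\frac{a^2}2,$$
  so $W(0)=w_0$, $|W|<9$, and $\rp W<-7.5$.  On the circle
  $|\zeta|=a$, with $\psi=\ip\zeta$,
  \begin{align}
    \rp W(\zeta)+e^{\rp\zeta}\bigl(8-|\sin\tfrac\psi2|\bigr)
    &=e^{\rp\zeta}\bigl(8(1-\cos\psi)-|\sin\tfrac\psi2|\bigr)
    +2\psi^2-\frac{a^2}2\nonumber\\
    &\le-\frac{a^2}2,\label{eq13}
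  \end{align}
  using $8(1-\cos\psi)\le4\psi^2$, $|\sin\frac\psi2|\ge\frac25|\psi|$,
  and $|\psi|\le\frac1{100}$.

  Let $|\eta-\eta_0|\le\eta_1$, so $\rp\eta\ge-\frac{a^2}4$.  With the
  disks $Z_\pm$ of Lemma \ref{lem5.4}, consider the points
  $$\vec p_\pm(\zeta,\phi,\eta)
  =\bigl(Z_\pm(\zeta,\phi),\ \delta(W(\zeta)-\eta)\bigr).$$
  At these points $y^4=\delta e^\zeta$.  Since $\delta^i=1$, the
  formulas (\ref{eq9}) take the values
  $$\tilde f_1(\zeta,\eta)=\frac{w_0e^\zeta}{W(\zeta)-\eta}-1,\qquad
  \tilde f_2(\zeta,\eta)=\left(\frac{W(\zeta)-\eta}{w_0}\right)^i-1.$$
  These functions are holomorphic near the closed bidisk
  $\{|\zeta|\le a,\ |\eta-\eta_0|\le\eta_1\}$, they do not depend on
  $\delta$, and they vanish at $(0,0)$.

  Step 3.  (An integral over its boundary) For $|\zeta|=a$, let
  $\alpha(\zeta)$ be the sign $-$ if $\ip\zeta\ge0$, and $+$
  otherwise.  By (\ref{eq13}) and Lemma \ref{lem5.4} (ii),
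  $$r\bigl(\vec p_{\alpha(\zeta)}(\zeta,\phi,\eta)\bigr)
  \le\delta\left(-\frac{a^2}2+\frac{a^2}4+O(t)\right),$$
  so these points lie in $\Sigma_\delta$ for large $k$.  Wherever the
  integrand is defined, let
  $$G_j^\pm(\zeta,\eta)=\frac1{2\pi}\int_0^{2\pi}
  g_j\bigl(\vec p_\pm(\zeta,\phi,\eta)\bigr)\,d\phi,$$
  and put
  \begin{equation}\label{eq14}
    J(\eta)=\sum_{j=1}^2\frac1{2\pi i}\int_{|\zeta|=a}
    \bigl(\tilde f_j(\zeta,\eta)-\tilde f_j(0,\eta)\bigr)\,
    G_j^{\alpha(\zeta)}(\zeta,\eta)\,\frac{d\zeta}\zeta.
  \end{equation}
  Then $J$ is holomorphic near the disk $\{|\eta-\eta_0|\le\eta_1\}$,
  and $|J|\le CS$ on that disk.  From $\tilde f_j(0,0)=0$ and
  $f_1g_1+f_2g_2\equiv1$, we get $J(0)=1$.

  Step 4.  (Translating the disk into $\Omega$) Suppose
  $|\eta-\eta_0|\le1$, so $\rp\eta\ge C_0+1$.  For $|\zeta|\le a$ and
  $w=\delta(W(\zeta)-\eta)$, we have $r\le-\delta$ on the whole slice
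  $D_t\times\{w\}$, which is therefore contained in $\Sigma_\delta$.
  Applying Lemma \ref{lem5.4} (iii) to $g_j(\,\cdot\,,w)$,
  $$|G_j^+(\zeta,\eta)-G_j^-(\zeta,\eta)|\le CtS.$$
  So replacing $G_j^{\alpha(\zeta)}$ by $G_j^+$ changes (\ref{eq14})
  by at most $CtS$.  After this replacement the integral is zero by
  Cauchy's formula, because $G_j^+(\,\cdot\,,\eta)$ is now holomorphic
  near $\{|\zeta|\le a\}$.  Hence $|J(\eta)|\le CtS$ for
  $|\eta-\eta_0|\le1$.

  Step 5.  (Three circles) By Proposition \ref{prop2.4} (ii),
  $$1=|J(0)|\le Ct^\vartheta S=C\delta^\kappa S,$$
  which is (\ref{eq12}).
\end{proof}

\begin{cor}\label{cor5.2}
  The domain $\Omega$ is not dense in the maximal ideal space of
  $H^\infty(\Omega)$.  For $p>2n/\kappa$, the equation
  $f_1g_1+f_2g_2=1$ has no solution in the Bergman space
  $A^p(\Omega)$ or in the Hardy space $H^p(\Omega)$.
\end{cor}
\begin{proof}
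  The functions $f_1$ and $f_2$ generate a proper ideal, so some
  character annihilates both.  By Lemma \ref{lem4.4}, it is not in the
  closure of $\Omega$.  For $g\in A^p(\Omega)$, the mean value
  inequality gives $|g|\le C\dist(\,\cdot\,,\partial\Omega)^{-2n/p}$,
  which is incompatible with (\ref{eq11}).  Finally,
  $H^p(\Omega)\subseteq A^p(\Omega)$.
\end{proof}

\begin{rem}\label{rem5.3}
  In other respects $\Omega$ is well behaved.  The sets $\{r<c\}$ form
  a Stein neighborhood basis of $\overline\Omega$, and the entire
  function $e^w$ peaks at the only weakly pseudoconvex point.  The map
  $\mathbf f$ extends holomorphically across every other boundary
  point.  Some restriction on $p$ is necessary in Corollary
  \ref{cor5.2}: since $r$ is plurisubharmonic, there is a solution in
  $H^2(\Omega)$ by \cite{a}.
\end{rem}

\begin{lem}\label{lem5.4}
  For all sufficiently small $t>0$, there are continuous maps
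  $$Z_+,Z_-:\{|\zeta|<1\}\times[0,2\pi]\to D_t,$$
  holomorphic in $\zeta$, with the following properties, where the
  constants do not depend on $t$, $\zeta$, or $\phi$:
  \begin{enumerate}[\rm (i)]
  \item At $\vec z=Z_\pm(\zeta,\phi)$, $y=t^Ne^{\zeta/4}$;
  \item At $\vec z=Z_\pm(\zeta,\phi)$,
    $$Q(\vec z)+\|\vec z\|^{2M}=t^{4N}\left(e^{\rp\zeta}
    \bigl(8\pm\sin(\tfrac12\ip\zeta)\bigr)+O(t)\right);$$
  \item For any bounded, invariant, holomorphic function $F$ on $D_t$,
    $$\left|\int_0^{2\pi}\bigl(F(Z_+(\zeta,\phi))-F(Z_-(\zeta,\phi))\bigr)
    \,d\phi\right|\le Ct\sup_{D_t}|F|.$$
  \end{enumerate}
\end{lem}
\begin{proof}
  Step 1.  (A level surface) Fix $\zeta$ and work on the surface
  $$v=t^{2A}e^{\zeta/(4A-4)},$$
  where $y=t^Ne^{\zeta/4}$ and $\frac12t^{2A}\le|v|\le2t^{2A}$.  Each
  $(s,x)$ with $u_1\ne0$ determines one orbit in this surface, by
  $\mu=v/u_1$.  Put $\xi=u_1^A/v$.  Then $\lambda=y/\xi$, so
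  \begin{equation}\label{eq15}
    \bV=y\cdot\left(b/\xi,\ 1,\ u_1^5/\xi,\ u_2^5/\xi\right).
  \end{equation}
  Call $(s,x)$ \emph{admissible} if
  $$t^7\le|\xi|\le t^{-1},\qquad|x|\le2|\xi|+t^4,\qquad|R(x)|\ge t^{14}.$$
  At an admissible point, $|u_1|=|v\xi|^{1/A}$ with $A=500$, so for
  small $t$,
  \begin{equation}\label{eq16}
    t^{2.1}\le|u_1|\le t^{1.9},\qquad\mbox{and in particular}\qquad
    t^6\le|u_1|^{5/2}\le t^4.
  \end{equation}
  It follows that
  $\|\bu\|\le Ct^{1.9}\max\{1,|\xi|\}\le Ct^{0.9}$, and
  $\|\bu\|^5/|\xi|\le Ct^{2.5}$.  By (\ref{eq2}),
  \begin{equation}\label{eq17}
    |b-x|\le Ct^2.
  \end{equation}
  Also $|s|=|u_1/R|^{1/2}\le t^{-7}$, $|x|\le3/t$, and
  $|z_0|=|v/u_1|^{1/19}\le t^{50}$.  So $\|\vec z\|\le t$ and
  $\|\vec z\|^{2M}\le t^{4N+2}$.  By (\ref{eq15}), at any admissible
  point where $|b/\xi|\le3$,
  \begin{equation}\label{eq18}
    Q(\vec z)+\|\vec z\|^{2M}
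    =t^{4N}\left(K\bigl(e^{\zeta/4}b/\xi,\ e^{\zeta/4},0,0\bigr)+O(t)\right),
  \end{equation}
  so the orbit lies in $D_t$.  An invariant holomorphic function $F$
  with $|F|\le1$ on $D_t$ therefore defines a holomorphic function of
  $(s,x)$, bounded by $1$, near all such points.

  Step 2.  (Three sets of admissible points) For $|x|<\frac12$ we also
  use the coordinates $(q,x)$, where $q=sR(x)^{1/2}$ with the
  principal root.  In these coordinates $u_1=q^2$, and $\xi=q^{2A}/v$
  depends only on $q$.  For $|\alpha|=1$, consider:
  \begin{itemize}
  \item the curve $X_\alpha=\{(s,x):x=\alpha\xi,\ x\in\Delta\}$, where
    $\Delta=\{t\le|x|\le t^{-1},\ |R(x)|\ge t^{14}\}$;
  \item the family of disks $\{(q,x):|\xi|=t,\ |x|\le2t\}$;
  \item the annulus
    $Y_\alpha=\{(q,x):x=\alpha\xi-\epsilon q^5,\ t^7\le|\xi|\le t\}$.
  \end{itemize}
  All these points are admissible.  For $Y_\alpha$ this uses
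  $|q|^5\le t^4$, which holds because (\ref{eq16}) depends only on the
  bounds for $\xi$.  On the first two sets $|\xi|\ge t$, so
  $b/\xi=x/\xi+O(t)$ by (\ref{eq17}).  On $Y_\alpha$ we have
  $|x|\le2t$, and
  $$b=\alpha\xi+\epsilon q^5\bigl(R(x)^{-5/2}\chi(x)-1\bigr)
  =\alpha\xi+O(t^4\cdot t^6),$$
  so $b/\xi=\alpha+O(t^3)$.  Thus $|b/\xi|\le3$ on all three sets, and
  Step 1 applies to them.

  Let $\Gamma$ be the circle $\{|\xi|=t\}$ in the $q$ plane,
  parametrized by
  $$q=t^{1+1/(2A)}e^{\zeta/(4N)}e^{i\phi},\qquad\xi=te^{2Ai\phi}.$$
  The points $(q,\pm\xi)$ give values of $(\mu,s,x)$ which are
  holomorphic in $\zeta$ and continuous in $(\zeta,\phi)$.  Let
  $Z_\pm$ be lifts of these maps to $\co^3$, which exist because the
  parameter space is simply connected.  Property (i) holds by
  construction, and (ii) follows from (\ref{eq18}) and Lemma
  \ref{lem3.1} (iv).

  Step 3.  (Cauchy's theorem on $X_\alpha$) The curve $X_\alpha$ has
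  the equation $s^{2A}=xv/(\alpha R(x)^A)$, so it is an unbranched
  covering of $\Delta$ with $2A$ sheets.  On it, consider the
  holomorphic $1$-form
  $$\omega=\frac{dx}{s^5R(x)^3},\qquad
  |\omega|=\frac{|dx|}{|u_1|^{5/2}|R|^{1/2}}
  \le t^{-6}\frac{|dx|}{|R|^{1/2}}.$$
  On the circle $|x|=t^{-1}$, $|R|^{-1/2}\le2t^8$.  The sixteen curves
  $|R|=t^{14}$ have length $O(t^{14})$, and on them
  $|R|^{-1/2}=t^{-7}$.  So the integral of $|\omega|$ over the part of
  $\partial X_\alpha$ above these seventeen curves is $O(t)$.  The
  rest of $\partial X_\alpha$ lies above $|x|=t$, and is parametrized
  by $(q,\alpha\xi)$, $q\in\Gamma$.  There $\omega$ is equal to
  $$\omega_0=\alpha\,q^{-5}R(\alpha\xi)^{-1/2}\,d\xi.$$
  From now on, write $F$ in the coordinates $(q,x)$.  Since
  $\int_{\partial X_\alpha}F\omega=0$,
  \begin{equation}\label{eq19}
    \int_\Gamma F(q,\alpha\xi)\,\omega_0=O(t).
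  \end{equation}

  Step 4.  (Cauchy's theorem on $Y_\alpha$) The form $\omega_0$ is
  holomorphic in $q$ on the annulus $\{t^7\le|\xi|\le t\}$.  The
  integral of $|\omega_0|$ over the inner circle is
  $O(t^{-6}\cdot t^7)$.  So
  \begin{equation}\label{eq20}
    \int_\Gamma F(q,\alpha\xi-\epsilon q^5)\,\omega_0=O(t).
  \end{equation}

  Step 5.  (Subtracting) For $q\in\Gamma$, the function
  $F(q,\,\cdot\,)$ is holomorphic and bounded by $1$ on
  $\{|x|\le2t\}$.  So $|F_x|\le C/t$ and $|F_{xx}|\le C/t^2$ for
  $|x|\le\frac32t$, and
  $$F(q,\alpha\xi)-F(q,\alpha\xi-\epsilon q^5)
  =\epsilon q^5\left(F_x(q,\alpha\xi)+O(t^2)\right).$$
  Subtract (\ref{eq20}) from (\ref{eq19}).  The factor $q^5$ cancels
  the factor $q^{-5}$ of $\omega_0$.  On $\Gamma$,
  $R(\alpha\xi)^{-1/2}=1+O(t^{16})$ and $\int_\Gamma|d\xi|=4\pi At$,
  and $\epsilon$ is a fixed positive number, so
  $$\int_\Gamma F_x(q,\alpha\xi)\,d\xi=O(t).$$
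  Since $d\xi=2Ai\xi\,d\phi$, this says that
  $$\frac{\partial}{\partial\alpha}\int_0^{2\pi}F(q,\alpha\xi)\,d\phi=O(t),$$
  uniformly for $|\alpha|=1$.  Integrating along a half circle from
  $\alpha=-1$ to $\alpha=1$ gives (iii).
\end{proof}

The construction uses two dimensions for the corner, one for the
variable $V_1$, and one for the curve $X_\alpha$.  It also depends on
the degeneracy of the Levi form, so it says nothing about strongly
pseudoconvex domains such as the ball.

\begin{question}\label{question5.5}
  Is there a bounded pseudoconvex domain with real analytic boundary
  in $\co^2$ or $\co^3$ for which the corona theorem fails?
\end{question}

\section{Polynomial and rational examples}\label{sec6}

Lemma \ref{lem5.4} shows that no holomorphic function can take the
place of the real polynomial $b$.  The first Example shows how the
most natural candidates fail, one at each kind of end used in the
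proof.

\begin{example}\label{ex6.1}
  Use the notation of the proof of Lemma \ref{lem5.4}.  On
  $X_1\cup Y_1$, the function $\lambda b$ is equal to $y(1+O(t))$.
  The three functions
  $$F_1=\lambda x,\qquad F_2=\lambda(x+\epsilon s^5),\qquad
  F_3=\lambda(x+\epsilon s^5R^3)$$
  are invariant holomorphic polynomials in $\vec z$ which agree with
  $\lambda b$ where $s=0$.  By (\ref{eq16}), for small $t$:
  \begin{itemize}
  \item $|F_1/y|\ge\epsilon|q|^5t^{-7}-1\ge c/t$ on the inner boundary
    circle of $Y_1$;
  \item $|F_2/y|\ge c|u_1|^{5/2}t^{-35}-1\ge c/t$ on $X_1$ where
    $|R|=t^{14}$;
  \item $|F_3/y|\ge c|u_1|^{5/2}t^{-7}-1\ge c/t$ on $X_1$ where
    $|x|=t^{-1}$.
  \end{itemize}
  Each correction repairs one end at the expense of another.  The real
  polynomial $\chi$ escapes this because it vanishes to fifth order at
  all sixteen roots of $R$ and has degree only $30$, where a
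  holomorphic polynomial would need degree $80$.
\end{example}

\begin{example}\label{ex6.2}
  Uniform corona estimates on $\Omega$ fail even for rational data of
  fixed degree with no poles on $\overline\Omega$.  For $\delta>0$,
  let
  $${\mathbf f}_\delta=\left(\frac{w_0y^4-w}{w+\delta w_0},\
  \frac{w-\delta w_0}{w+\delta w_0}\right).$$
  The components are bounded on $\Omega$ by $17$ and $1$.  There is
  also a positive lower bound for $\|{\mathbf f}_\delta\|$ independent
  of $\delta$, since otherwise (\ref{eq10}) would hold along some
  sequence in $\Omega$.  By Cartan's Theorem B on a Stein neighborhood,
  each ${\mathbf f}_\delta$ has a left inverse holomorphic near
  $\overline\Omega$.

  However, ${\mathbf f}_\delta$ is invariant, and its values at the
  points $\vec p_\pm(\zeta,\phi,\eta)$ are given by holomorphic
  functions of $(\zeta,\eta)$ which do not depend on $\delta$ and
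  vanish at $(0,0)$.  These are the only properties of $\mathbf f$
  used to prove (\ref{eq12}).  So for all small $\delta$, every left
  inverse $\mathbf g$ of ${\mathbf f}_\delta$ on $\Omega$ satisfies
  $\sup_\Omega\|{\mathbf g}\|\ge c\,\delta^{-\kappa}$.
\end{example}

\end{document}
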